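\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Equidistribution in irrational classes]{Generic equidistribution of periodic orbits in irrational Hamiltonian isotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every Hamiltonian isotopy class of area-preserving diffeomorphisms of a closed surface of genus $g$, a $C^\infty$-generic map either has exactly $\max(0,2g-2)$ periodic points or has equidistributed periodic orbits. Earlier results of this kind assume that the class is rational. The first alternative does not occur when $g\geq 2$ and the mapping class has infinite order, or when the flux is Liouville. The proof has two parts. A topological argument writes the asymptotic cycle of the area as a linear combination of periodic orbits. Blowing up these orbits produces a rational map, to which the Weyl law for PFH spectral invariants applies.
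\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Statement of main results}
Let $\Sigma$ be a closed, connected, oriented surface of genus $g$ with an area form $\omega$ of total area $1$, and put
$$n_g=\max(0,2g-2).$$
Prasad \cite{Pra24} proved that the periodic orbits of a $C^\infty$-generic area-preserving diffeomorphism of $\Sigma$ equidistribute. He also proved the finer statement that this holds generically within each \emph{monotone}, or equivalently \emph{rational}, Hamiltonian isotopy class. Our main theorem makes no assumption on the class.

\begin{thm}\label{thm:main}
Let $\Phi$ be any Hamiltonian isotopy class of area-preserving diffeomorphisms of $\Sigma$. A $C^\infty$-generic map in $\Phi$ either has exactly $n_g$ periodic points or has an equidistributed sequence of orbit sets.
\end{thm}

The number $n_g$ is the minimum that the Lefschetz formula allows for a generic map. The second theorem excludes the first alternative in three families of classes. Rational and Liouville classes are defined in \S\ref{subsec:torus}. Every rational class is Liouville, so part (c) contains \cite[Theorem 1.2]{Pra24}.

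\begin{thm}\label{thm:classes}
A $C^\infty$-generic map in $\Phi$ has an equidistributed sequence of orbit sets in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $g\geq2$ and the mapping class of $\Phi$ has infinite order;
\item $g\geq 2$ and a map in $\Phi$ has an iterate which is isotopic to the identity and whose rotation vector is a real multiple of a rational class;
\item $\Phi$ is Liouville.
\end{enumerate}
\end{thm}

\begin{exe}
For $g\geq2$, the Hamiltonian isotopy classes within one mapping class form an affine space over $H_1(\Sigma;\bR)$. If the mapping class fixes a nonzero element of $H_1(\Sigma;\bR)$, then the rational classes have Lebesgue measure zero in this space. This is the case for Dehn twists and for pseudo-Anosov elements of the Torelli group. For these mapping classes, part (a) covers the whole affine space, with no arithmetic condition.
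\end{exe}

\begin{exe}\label{ex:torus}
Let $\Phi$ be the class of the translation of $\bR^2/\bZ^2$ by a vector $v$. Theorem \ref{thm:main} says that a generic map in $\Phi$ with one periodic point has equidistributed periodic orbits. If $v$ is Diophantine, Herman \cite{Her79} showed that all maps in $\Phi$ near the translation are conjugate to it. So the first alternative cannot be deleted from Theorem \ref{thm:main}. If instead for each $n$ there is an integer $q\geq2$ with $\operatorname{dist}(qv,\bZ^2)\leq q^{-n}$, then part (c) gives generic equidistribution in all of $\Phi$.
\end{exe}

We use the terminology of \cite{Pra24}. An \textbf{orbit set} of $\phi$ is a nonempty finite formal sum $\cO=\sum_k a_kS_k$ of simple periodic orbits with real coefficients $a_k>0$. For a function $f$ on $\Sigma$ we put
$$\cO(f)=\sum_k a_k\sum_{x\in S_k}f(x),\qquad |\cO|=\cO(1).$$
A sequence $(\cO_N)$ is \textbf{equidistributed} if $\cO_N(f)/|\cO_N|\to\int_\Sigma f\omega$ for all $f\in C^\infty(\Sigma)$.

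\begin{cor}\label{cor:equiv}
Let $\Phi$ be any Hamiltonian isotopy class. For a $C^\infty$-generic $\phi\in\Phi$ the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\phi$ has an equidistributed sequence of orbit sets;
\item the periodic points of $\phi$ are dense;
\item $\phi$ has more than $n_g$ periodic points;
\item $\phi$ has positive topological entropy.
\end{enumerate}
They hold generically on a nonempty open subset of $\Phi$. They hold generically on all of $\Phi$ if and only if the maps satisfying \textup{(iii)} are dense in $\Phi$.
\end{cor}

Generic density of periodic points was proved for Hamiltonian diffeomorphisms by Asaoka--Irie \cite{AI16}, and for rational classes in \cite{CGPZ21, EH21, CGPPZ21}. Edtmair--Hutchings \cite[\S1.1]{EH21} ask which classes have this property. Equidistribution has since been extended to surfaces with boundary \cite{PP25}, to punctured surfaces \cite{Zho24}, and to perturbations of stable hypersurfaces \cite{CEP26}. These works either assume rationality or allow the perturbation to change the flux. By the Kuratowski--Ulam theorem, genericity in the full group gives the conclusion for some residual set of classes, but it does not identify them. As far as we know, Theorems \ref{thm:main} and \ref{thm:classes} are new even with ``equidistributed'' weakened to ``dense''.

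\begin{rem}
One would like generic equidistribution in \emph{every} class when $g\geq2$. We do not prove this. The remaining classes have a finite-order mapping class and satisfy neither (b) nor (c). Some of them contain maps with exactly $2g-2$ periodic points, modelled on minimal translation flows \cite{LS22}. We do not know whether such maps can fill an open subset of their class. By Corollary \ref{cor:equiv}, that is the only possible obstruction. On the torus, we leave open whether the first alternative occurs for the non-Liouville classes of powers of Dehn twists, and for translations that are neither Diophantine nor Liouville.
\end{rem}

\subsection{Outline of proofs}
The area defines an asymptotic cycle $\cC(\phi)$ in the first homology of the mapping torus of $\phi$. The class of $\phi$ is rational exactly when $\cC(\phi)$ is, and only then is the Weyl law of \cite{CGPZ21} available. Let $V(\phi)$ be the real span of the homology classes of the periodic orbits. Equidistribution forces $\cC(\phi)\in V(\phi)$. We show that this necessary condition can replace rationality.

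If each point of a periodic orbit $S$ is replaced by a disk of area $a$, the asymptotic cycle changes by $a[S]$. When $\cC(\phi)\in V(\phi)$, inserting small disks along finitely many orbits therefore makes it rational. On the new surface we find nearly equidistributed orbit sets, using perturbations that vanish near the disks, and then we collapse the disks. The search for these orbit sets is a variant of the argument of Marques--Neves--Song \cite{MNS19}, Irie \cite{Iri21} and Prasad \cite{Pra24}. Blowing up a fixed point by means of the Birkhoff normal form comes from \cite{AI16}. Choosing the area of an attached disk to achieve rationality comes from \cite{Pra25, PP25}. In \cite{Pra25} one disk rescales the rotation vector. Here many disks are used to change its direction.

It remains to show that $\cC(\phi)\in V(\phi)$ when a generic $\phi$ has more than $n_g$ periodic points. A theorem of Le Calvez--Sambarino \cite{LS22} lets us surround each periodic point by arcs of stable and unstable manifolds. The part of $\Sigma$ not reached by the resulting disks contains no periodic points, and a theorem of Koropecki \cite{Kor10} shows that it carries no genus. We deduce that a cohomology class which vanishes on the periodic orbits vanishes on $\cC(\phi)$. For maps isotopic to the identity, related comparisons between rotation vectors of measures and of periodic orbits appear in \cite{GLP25, GGL23}.

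\subsection{Organization of the paper}
Notation and quoted results are in \S\ref{sec:prelim}. Five supporting lemmas are stated in \S\ref{sec:lemmas}. The theorems are deduced from them in \S\ref{sec:proof}, and the lemmas are proved in \S\ref{sec:lemmaProofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Area-preserving and Hamiltonian diffeomorphisms}
Let $\cH$ be the space of smooth functions $H$ on $[0,1]\times\Sigma$ that vanish for $t$ near $0$ and $1$. For $H\in\cH$ or $H\in C^\infty(\Sigma)$, let $\varphi^t_H$ be the Hamiltonian flow and put $\phi^H=\phi\circ\varphi^1_H$. A Hamiltonian isotopy class is a set $\Phi=\{\phi^H:H\in\cH\}$. It is closed in $\Diff(\Sigma,\omega)$ for the $C^\infty$ topology, hence a Baire space. A property is \textbf{generic} if it holds on a residual set.

The \textbf{rotation vector} of an area-preserving isotopy from the identity, generated by vector fields $X_t$, is the class $\zeta\in H_1(\Sigma;\bR)$ such that
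$$\langle[\beta],\zeta\rangle=\int_0^1\!\int_\Sigma\beta(X_t)\,\omega\,dt$$
for all closed one-forms $\beta$. It is Poincar\'e dual to the flux and additive under composition. It vanishes on Hamiltonian isotopies, and an isotopy on which it vanishes ends at a Hamiltonian diffeomorphism \cite{Ban78}.

\subsection{Orbits and orbit sets}\label{subsec:orbits}
A \textbf{simple periodic orbit} $S$ is a finite set that $\phi$ permutes cyclically. It is \textbf{nondegenerate} if $1$ is not an eigenvalue of $D\phi^{|S|}$ along $S$. Such an orbit persists under $C^1$-small perturbations. The map $\phi$ is \textbf{nondegenerate} if none of these eigenvalues, for any $S$, is a root of unity. We will use the following fact.

\begin{lem}[{\cite[Lemma 3.1]{Pra24}}]\label{lem:nondeg}
Given finitely many simple periodic orbits of $\phi$, there are arbitrarily $C^\infty$-small Hamiltonian perturbations of $\phi$ for which they are nondegenerate simple periodic orbits.
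\end{lem}

\subsection{The mapping torus and the asymptotic cycle}\label{subsec:torus}
The mapping torus is $M_\phi=[0,1]\times\Sigma/(1,x)\sim(0,\phi(x))$. The vector field $\partial_t$ and the form $\omega$ induce a vector field $R$ and a closed two-form $\omega_\phi$ on $M_\phi$. A simple periodic orbit $S$ gives a closed orbit $\Theta_S$ of $R$, with homology class $[S]$. We write $V(\phi)\subset H_1(M_\phi;\bR)$ for the span of all the classes $[S]$. The \textbf{degree} of a homology class is its pairing with $[dt]$. The classes of degree zero form the image of $\iota_*$, where $\iota:\Sigma\to M_\phi$ includes the fiber $t=0$.

The \textbf{asymptotic cycle} $\cC(\phi)\in H_1(M_\phi;\bR)$ is the Poincar\'e dual of $[\omega_\phi]$. That is, for closed one-forms $\alpha$,
\begin{equation}\label{eq:cycle}
\langle[\alpha],\cC(\phi)\rangle=\int_{M_\phi}\alpha(R)\,dt\wedge\omega_\phi .
\end{equation}
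We keep this formula on surfaces whose area is not $1$.

Let $(T_t)$ be an area-preserving isotopy from the identity to $T$, stationary near its endpoints, with generator $X_t$ and rotation vector $\zeta$. The map $(t,x)\mapsto(t,T_t(x))$ identifies $M_{\phi\circ T}$ with $M_\phi$. It preserves volume and sends $R$ to $R+X_t$. Under this identification, \eqref{eq:cycle} gives
\begin{equation}\label{eq:flux}
\cC(\phi\circ T)=\cC(\phi)+\iota_*\zeta .
\end{equation}
In particular, the next two notions depend only on the Hamiltonian isotopy class.

We call $\phi$ \textbf{rational} if $\cC(\phi)$ is a real multiple of a rational class. This is equivalent to monotonicity in the sense of \cite{Pra24}. We call $\phi$ \textbf{Liouville} if for every $n\geq1$ there are an integer $q\geq2$ and an integral class $\Gamma$ of degree $q$ with
\begin{equation}\label{eq:liouville}
\|q\,\cC(\phi)-\Gamma\|\leq q^{-n}.
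\end{equation}
This condition does not depend on the norm chosen on $H_1(M_\phi;\bR)$.

\subsection{Generic maps}
Let $\cG\subset\Diff(\Sigma,\omega)$ be the set of maps with the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item The map is nondegenerate.
\item Stable and unstable manifolds of hyperbolic periodic points meet only transversally.
\item Every neighborhood of an elliptic periodic point contains a closed disk around that point which is bordered by finitely many arcs of stable and unstable manifolds of a hyperbolic periodic point.
\end{enumerate}
These are the standing assumptions of \cite{LS22}, with (G2) in its usual, slightly stronger, form. Conditions (G1) and (G2) are generic by Robinson \cite{Rob70}, and (G3) is generic by Zehnder \cite{Zeh73}. The perturbations that achieve them are supported in disks, and so are Hamiltonian. Hence $\cG\cap\Phi$ is residual in every Hamiltonian isotopy class $\Phi$.

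The manifolds $W^s(z)$ and $W^u(z)$ are those of the point $z$, not of its whole orbit. A \textbf{branch} is a component of $W^s(z)\setminus\{z\}$ or $W^u(z)\setminus\{z\}$.

\begin{thm}[{\cite[Proposition 1.3, Theorems 1.4, 1.6 and 2.4]{LS22}}]\label{thm:LS}
Let $\phi\in\cG$. Then $\phi$ has at least $n_g$ periodic points, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If it has more than $n_g$, then it has a hyperbolic periodic point, and every hyperbolic periodic point has a transverse homoclinic point.
\item If it has exactly $n_g$, then they are all hyperbolic and $g\geq1$. If also $g\geq2$, then some iterate of $\phi$ is isotopic to the identity.
\item \textup{(Mather)} The four branches of a hyperbolic periodic point have the same closure.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Kor10}}]\label{thm:Kor}
Let $f$ be a homeomorphism of $\Sigma$ without wandering points. Let $K\neq\Sigma$ be a nonempty, compact, connected, invariant set without periodic points. Then $K$ is annular. In particular, it has an open neighborhood homeomorphic to an annulus.
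\end{thm}

\subsection{PFH spectral invariants}
A \textbf{family} is a smooth map $\tau\mapsto H^\tau\in\cH$ defined on a closed cube in $\bR^N$. Given a map $\phi$, a family $H$, a point $x$ and an integer $p\geq1$, put
$$v_p(H,\tau,x)=\frac1p\sum_{l=0}^{p-1}\int_0^1(\nabla_\tau H^\tau)\Big(t,\varphi^t_{H^\tau}\big((\phi^{H^\tau})^l(x)\big)\Big)\,dt\in\bR^N.$$
This vector depends continuously on $(H,\tau,x)$. All that we need about the spectral invariants of periodic Floer homology (PFH) is contained in the next statement.

\begin{thm}[\cite{CGPZ21, Pra24}]\label{thm:PFH}
Let $\phi$ be rational and nondegenerate. There are positive integers $d_m$ and functions $\ell_m:\cH\to\bR$, for $m\geq1$, with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item $|\ell_m(H)-\ell_m(K)|\leq\|H-K\|_{C^0}$.
\item $\ell_m(H)\to\int_0^1\int_\Sigma H\,\omega\,dt$ as $m\to\infty$.
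\item Let $H$ be a family and $\tau$ an interior parameter. Suppose that $\phi^{H^\tau}$ is nondegenerate and that $\sigma\mapsto\ell_m(H^\sigma)$ is differentiable at $\tau$. Then the gradient at $\tau$ is a convex combination of vectors $v_p(H,\tau,x)$ with $p\leq d_m$ and $(\phi^{H^\tau})^p(x)=x$.
\end{enumerate}
Moreover, a family that vanishes for $t$ in a fixed neighborhood of $\{0,1\}$ is a $C^\infty$ limit of families $H$ such that $\phi^{H^\tau}$ is nondegenerate for almost every $\tau$.
\end{thm}

In the notation of \cite{Pra24},
$$\ell_m(H)=d_m^{-1}\Big(c_{\sigma_m}(H;\mathbf S_m)-c_{\sigma_m}(0;\mathbf S_m)+\int_{\Theta_m}H\,dt\Big).$$
Properties (P1), (P2) and (P3) are Proposition 2.1, Theorems 2.3--2.4 and Lemma 3.3 of that paper. The last assertion is its Lemma 3.2, combined with the time reparameterization in its \S4.4.2.

For Liouville classes we also need an existence result with an explicit degree.

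\begin{thm}[\cite{CGPPZ21}; see {\cite[Theorem 1.16]{Edt22}}]\label{thm:generator}
Let $g\geq1$ and let $\phi$ be nondegenerate. Suppose that $q\,\cC(\phi)$ is an integral class for some integer $q\geq1$. Then $\phi$ has an orbit set $\cO$ with integer coefficients, in which hyperbolic orbits have coefficient $1$, such that $|\cO|=g-1+(g+1)q$.
\end{thm}

Here is the translation from the cited result. Let $c_1$ be the first Chern class of the vertical tangent bundle of $M_\phi$. That result says that PFH is nonzero in each class $\Gamma$ of degree greater than $n_g$ for which $c_1+2\PD(\Gamma)$ is a real multiple of $[\omega_\phi]$. Since $M_\phi$ is spin, $c_1=-2\PD(\Gamma_0)$ for an integral class $\Gamma_0$, which has degree $g-1$. Take $\Gamma=\Gamma_0+(g+1)q\,\cC(\phi)$, and let $\cO$ be any generator of the chain complex.

\section{Supporting lemmas}\label{sec:lemmas}

\subsection{Near equidistribution with prescribed perturbations}
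The first lemma refines \cite[Proposition 4.2]{Pra24} by taking the perturbation in the span of the test functions.

\begin{lem}\label{lem:rational}
Let $\phi$ be a rational area-preserving diffeomorphism of a closed connected surface of any area. Let $f_1,\dots,f_N$ be smooth functions, with mean values $\bar f_1,\dots,\bar f_N$, and let $\epsilon>0$. Then there are arbitrarily small $\tau\in\bR^N$ such that, for $f=\sum_i\tau_if_i$, the map $\phi^f$ has an orbit set $\cO$ with
$$\big|\cO(f_i)/|\cO|-\bar f_i\big|<\epsilon\qquad(1\leq i\leq N).$$
\end{lem}

\subsection{Blowing up periodic orbits}

\begin{lem}\label{lem:blowup}
Let $\phi\in\Diff(\Sigma,\omega)$ be nondegenerate. Let $S_1,\dots,S_k$ be distinct simple periodic orbits with union $P$, and let $a_1,\dots,a_k>0$. There are a closed connected surface $(\hat\Sigma,\hat\omega)$, a smooth area-preserving diffeomorphism $\hat\phi$ of it, and a continuous map $b:\hat\Sigma\to\Sigma$ with $b\circ\hat\phi=\phi\circ b$, such that:
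\begin{enumerate}[label=\textup{(\roman*)}]
\item for $x\in S_j$, the set $b^{-1}(x)$ is a closed disk of area $a_j$;
\item $b$ restricts to an area-preserving diffeomorphism $\hat\Sigma\setminus b^{-1}(P)\to\Sigma\setminus P$;
\item the induced map $M_{\hat\phi}\to M_\phi$ is an isomorphism on integral homology, and it sends $\cC(\hat\phi)$ to $\cC(\phi)+\sum_ja_j[S_j]$.
\end{enumerate}
\end{lem}

\subsection{Neighborhoods of periodic points and of aperiodic sets}
A \textbf{box} is a closed topological disk of area less than $1/2$ whose boundary is a finite union of compact arcs, each lying in the stable or unstable manifold of a hyperbolic periodic point. The image of a box under $\phi^{\pm1}$ is a box.

\begin{lem}\label{lem:boxes}
Let $\phi\in\cG$ have more than $n_g$ periodic points. Then each periodic point $z$ lies in the interior of arbitrarily small boxes. If $z$ is hyperbolic, their boundary arcs can be taken in $W^s(z)$ and $W^u(z)$.
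\end{lem}

\begin{lem}\label{lem:planar}
Let $\phi\in\Diff(\Sigma,\omega)$, and let $U$ be a nonempty invariant open set that contains all periodic points. Then each point of $\Sigma$ lies in the interior of a compact connected subsurface $Z$ of genus zero with $\emptyset\neq\partial Z\subset U$.
\end{lem}

\subsection{Changing the flux away from a finite set}

\begin{lem}\label{lem:twist}
For $r\geq1$ and $\epsilon>0$ there is $\eta>0$ with the following property. Let $Q\subset\Sigma$ be finite, and let $\zeta\in H_1(\Sigma;\bR)$ satisfy $(|Q|+1)^{r+1}\|\zeta\|<\eta$. Then there is an area-preserving isotopy with rotation vector $\zeta$, equal to the identity near $Q$, whose endpoint is $\epsilon$-close to the identity in $C^r$.
\end{lem}

\section{Generic equidistribution}\label{sec:proof}

\subsection{The main propositions}
Fix a class $\Phi$. Let $\cN\subset\Phi$ be the set of maps for which more than $n_g$ points lie on nondegenerate simple periodic orbits. This set is open. The theorems rest on three propositions.

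\begin{prop}\label{prop:span}
If $\phi\in\cG$ has more than $n_g$ periodic points, then $\cC(\phi)\in V(\phi)$.
\end{prop}

\begin{prop}\label{prop:near}
Let $\phi$ be nondegenerate with $\cC(\phi)\in V(\phi)$. Let $f_1,\dots,f_N\in C^\infty(\Sigma)$ and $\epsilon>0$. Then there are arbitrarily $C^\infty$-small $f\in C^\infty(\Sigma)$ such that $\phi^f$ has an orbit set $\cO$ with
\begin{equation}\label{eq:near}
\Big|\frac{\cO(f_i)}{|\cO|}-\int_\Sigma f_i\,\omega\Big|<\epsilon\qquad(1\leq i\leq N).
\end{equation}
\end{prop}

\begin{prop}\label{prop:liouville}
If $\Phi$ is Liouville, then $\cN$ is dense in $\Phi$.
\end{prop}

We first deduce the results of \S\ref{sec:intro} from them.

\subsection{Proof of Theorem \ref{thm:main}}
Choose a $C^0$-dense sequence $(f_i)$ in $C^\infty(\Sigma)$. Let $\cD_N\subset\Phi$ consist of the maps that have an orbit set, made of nondegenerate simple orbits, satisfying \eqref{eq:near} with $\epsilon=1/N$. Each $\cD_N$ is open.

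A nonempty open subset of $\cN$ contains a map $\phi\in\cG$. By Proposition \ref{prop:span} we may apply Proposition \ref{prop:near} to $\phi$. Following it with Lemma \ref{lem:nondeg}, we find maps in $\cD_N$ arbitrarily close to $\phi$. Thus $\cD_N\cap\cN$ is dense in $\cN$, and the set
$$\mathcal R=\cG\cap\bigcap_{N\geq1}\big(\cD_N\cup(\Phi\setminus\overline{\cN})\big)$$
is residual in $\Phi$.

Let $\phi\in\mathcal R$, and suppose that its number of periodic points is not $n_g$. By Theorem \ref{thm:LS} and (G1), we have $\phi\in\cN$. Hence $\phi\in\cD_N$ for all $N$. The corresponding probability measures $\cO_N/|\cO_N|$ converge to $\omega$ on every $f_i$. By density, they converge to $\omega$ on every continuous function. \qed

\subsection{Proof of Theorem \ref{thm:classes} and Corollary \ref{cor:equiv}}
For Theorem \ref{thm:classes} it suffices to show that a generic map in $\Phi$ has more than $n_g$ periodic points. In case (a), this holds on all of $\cG\cap\Phi$ by Theorem \ref{thm:LS}(ii). In case (c), it holds on $\cN$, which is open and, by Proposition \ref{prop:liouville}, dense.

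In case (b), the hypothesis holds for every $\phi\in\Phi$, because the $k$-th iterates of two maps in $\Phi$ are Hamiltonian isotopic. For $g\geq2$, an area-preserving map isotopic to the identity whose rotation vector is a real multiple of a rational class has infinitely many periodic points \cite[Theorem A]{Pra25}, \cite{GLP25}. This proves Theorem \ref{thm:classes}.

For the corollary, take $\phi\in\mathcal R$. The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear, and (iii)$\Rightarrow$(i) was just proved. Theorem \ref{thm:LS}(i) gives (iii)$\Rightarrow$(iv). Conversely, a smooth surface diffeomorphism with positive entropy has infinitely many periodic points \cite{Kat80}.

The Hamiltonian group acts transitively on ordered $(n_g+1)$-tuples of distinct points, so $\Phi$ contains a map with more than $n_g$ fixed points. By Lemma \ref{lem:nondeg}, every map satisfying (iii) lies in $\overline{\cN}$. So $\cN$ is nonempty, and it is dense exactly when the maps satisfying (iii) are dense. This gives the last two assertions. \qed

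\subsection{Proof of Proposition \ref{prop:span}}
The subspace $V(\phi)$ is spanned by integral classes, so it is the common kernel of the integral cohomology classes that vanish on it. Fix $u\in H^1(M_\phi;\bZ)$ with $\langle u,[S]\rangle=0$ for all $S$. We must prove that $\langle u,\cC(\phi)\rangle=0$.

\subsubsection{The cyclic cover}
Represent $u$ by a smooth map $h:M_\phi\to\bR/\bZ$, and put $\xi(x)=\int_0^1dh(R)(t,x)\,dt$. Then
$$\langle u,[S]\rangle=S(\xi),\qquad\langle u,\cC(\phi)\rangle=\int_\Sigma\xi\,\omega .$$
The surface
$$\tilde\Sigma=\{(x,y)\in\Sigma\times\bR:\ h(0,x)=y \bmod 1\}$$
is a possibly disconnected cover of $\Sigma$, with deck group generated by $T(x,y)=(x,y+1)$. The map
$$\tilde\phi(x,y)=(\phi(x),\,y+\xi(x))$$
is a lift of $\phi$. It commutes with $T$ and preserves the lifted area form. Our assumption on $u$ says that \emph{every lift of a periodic point of $\phi$ is periodic for $\tilde\phi$.}

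We record a fact about disks in $\Sigma$ or $\tilde\Sigma$.
\begin{itemize}
\item[($*$)] If two closed disks of area less than $1/2$ meet, then one contains the other or their boundaries meet.
\end{itemize}
Otherwise the boundary of each would lie in the interior of the other. Their union would then be open and closed, whereas every component of the surface has area at least $1$.

\subsubsection{Heteroclinic intersections in the cover}
For hyperbolic periodic points $\tilde z,\tilde w$ of $\tilde\phi$, write $\tilde z\to\tilde w$ if $W^u(\tilde z)\cap W^s(\tilde w)\neq\emptyset$. We use the same notation in $\Sigma$. The inclination lemma and the shadowing lemma used below can be found in \cite{KH95}.

\begin{lem}\label{lem:relation}
The relation $\to$ in $\tilde\Sigma$ is an equivalence relation, and $\tilde z\to T^k\tilde z$ only if $k=0$.
\end{lem}

\begin{proof}
The relation is reflexive. It is transitive by (G2) and the inclination lemma.

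Suppose that $\tilde x\in W^u(\tilde z)\cap W^s(T^k\tilde z)$ with $k\neq0$. Let $\tilde f$ be an iterate of $\tilde\phi$ that fixes $\tilde z$, and drop the tildes for projections to $\Sigma$. Then $x$ is a transverse homoclinic point of $z$, so the closure of its $f$-orbit is a hyperbolic set. For large $n$, the periodic pseudo-orbit $f^{-n}(x),\dots,f^{n-1}(x)$ is closely shadowed by the orbit of a point $p=f^{2n}(p)$. Let $\tilde p$ be the lift of $p$ near $\tilde f^{-n}(\tilde x)$. Then $\tilde p$ is near $\tilde z$, and $\tilde f^{2n}(\tilde p)$ is near $\tilde f^{n}(\tilde x)$, which is near $T^k\tilde z$. Hence $\tilde f^{2n}(\tilde p)=T^k\tilde p$. This contradicts the periodicity of $\tilde p$.

Next we show that $\to$ is symmetric in $\Sigma$; compare \cite[\S3]{LS22}. Let $z\to w$ with $z\neq w$, and let $f$ be an iterate of $\phi$ that fixes both points. Choose disjoint boxes $D_z$ and $D_w$ as in Lemma \ref{lem:boxes}. For some $m$, the open set $\Int D_w\cap f^m(\Int D_z)$ is nonempty. Poincar\'e recurrence for this set gives arbitrarily large $n$ with $f^n(D_w)\cap D_z\neq\emptyset$. Neither of these two disks contains the other, because only the first contains $w$ and only the second contains $z$. By ($*$), their boundaries meet. For large $n$, the stable arcs of $f^n(\partial D_w)$ are close to $w$ and miss $D_z$. So $W^u(w)$ meets $\partial D_z$. Since it cannot meet $W^u(z)$, we get $w\to z$.

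Finally, let $\tilde z\to\tilde w$. By the previous paragraph, $\tilde w\to T^k\tilde z$ for some $k$. Transitivity gives $\tilde z\to T^k\tilde z$, so $k=0$ and $\tilde w\to\tilde z$.
\end{proof}

\subsubsection{The union of the boxes}
For each periodic point $z$, fix a box $D_z$ with $z$ in its interior. Put
$$U=\bigcup_z\bigcup_{n\in\bZ}\phi^n(\Int D_z),$$
and let $\tilde U$ be its preimage in $\tilde\Sigma$.

\begin{lem}\label{lem:components}
Each component $W$ of $\tilde U$ is invariant under some iterate of $\tilde\phi$, and $T^kW\neq W$ for $k\neq0$.
\end{lem}

\begin{proof}
The component $W$ contains a lift of some $\phi^n(\Int D_z)$, and hence a periodic point of $\tilde\phi$. This gives the first claim.

Suppose that $T^kW=W$, and join a point of $W$ to its image under $T^k$ by a path in $W$. The projection of this path is covered by the interiors of finitely many boxes. After discarding some, we may assume that none of these boxes contains another. Lifting them along the path gives disks $\tilde D_0,\dots,\tilde D_m=T^k\tilde D_0$ in which consecutive terms meet. Two distinct lifts of our boxes are never nested. So by ($*$), the set $\bigcup_i\partial\tilde D_i$ is connected.

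This set is a finite union of compact arcs, each lying in the stable or unstable manifold of a hyperbolic periodic point of $\tilde\phi$. If two of the arcs meet, their periodic points are equal or related by $\to$ in one direction. By connectedness and Lemma \ref{lem:relation}, all of these periodic points are equivalent. They include a point $\tilde z$ coming from $\partial\tilde D_0$ and the point $T^k\tilde z$ coming from $\partial\tilde D_m$. Hence $k=0$.
\end{proof}

\subsubsection{Returns to a planar subsurface}
Let $Z$ be a subsurface given by Lemma \ref{lem:planar} for the set $U$. By Lemma \ref{lem:components}, loops in $U$ lift to loops in $\tilde\Sigma$. The boundary circles of $Z$ lie in $U$ and generate $H_1(Z;\bZ)$, so the cover is trivial over $Z$. Let $\tilde Z$ be a lift. Its translates $T^k\tilde Z$ are pairwise disjoint.

Let $\cF$ be the finite, nonempty set of components of $\tilde U$ that meet $\partial\tilde Z$. By Lemma \ref{lem:components}, some iterate $\tilde\phi^{q}$ preserves every member of $\cF$, and the set
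$$I=\{k\in\bZ:\ \cF\cap T^k\cF\neq\emptyset\}$$
is finite. We claim that for all $n$ and $k$,
\begin{equation}\label{eq:returns}
\tilde\phi^{nq}(\tilde Z)\cap T^k\tilde Z\neq\emptyset\quad\Longrightarrow\quad k\in I.
\end{equation}

Since $0\in I$, we may assume that $k\neq0$. Put $A=\tilde\phi^{nq}(\tilde Z)$ and $B=T^k\tilde Z$. If $B$ missed $\partial A$, it would lie in the interior of $A$, since it is connected and meets $A$. This is impossible, because $A$ and $B$ have the same area and $\partial A\neq\emptyset$. So $B$ meets $\partial A$, and therefore meets some $W\in\cF$. The connected set $W$ also meets $\partial\tilde Z$, which is disjoint from $B$. Hence $W$ meets $\partial B$, which means that $W\in T^k\cF$. This proves \eqref{eq:returns}.

For almost every $x\in Z$, the Birkhoff average $\xi^*(x)=\lim_n\frac1n\sum_{l<n}\xi(\phi^l(x))$ exists, and $\phi^{nq}(x)\in Z$ for infinitely many $n\geq1$. Let $\tilde x\in\tilde Z$ be the lift of $x$. By \eqref{eq:returns}, at those times $\tilde\phi^{nq}(\tilde x)$ lies in the compact set $\bigcup_{k\in I}T^k\tilde Z$. So the Birkhoff sums of $\xi$ at $x$ are bounded along a subsequence, and $\xi^*(x)=0$. Finitely many subsurfaces $Z$ cover $\Sigma$. Therefore
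$$\langle u,\cC(\phi)\rangle=\int_\Sigma\xi\,\omega=\int_\Sigma\xi^*\omega=0. \qquad\qed$$

\subsection{Proof of Proposition \ref{prop:near}}
Choose simple periodic orbits $S_1,\dots,S_k$ whose classes form a basis of $V(\phi)$, and let $P$ be their union. Choose smooth functions $f_i'$ that are locally constant near $P$ and satisfy $\|f_i-f_i'\|_{C^0}<\epsilon/4$.

Since $\cC(\phi)\in V(\phi)$, for each $\eta>0$ the classes
$$\cC(\phi)+\sum_ja_j[S_j],\qquad 0<a_j<\eta,$$
form a nonempty open subset of $V(\phi)$. Rational classes are dense in $V(\phi)$. We may therefore choose $a_j>0$ so that this class is rational and so that $a=\sum_ja_j|S_j|$ satisfies $2a\|f_i'\|_{C^0}<\epsilon/4$ for all $i$.

Let $\hat\phi$ and $b$ be given by Lemma \ref{lem:blowup}. Then $\hat\phi$ is rational. The functions $\hat f_i=f_i'\circ b$ are smooth, since they are locally constant near $b^{-1}(P)$. The mean value of $\hat f_i$ is
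$$\frac1{1+a}\Big(\int_\Sigma f_i'\,\omega+\sum_ja_jS_j(f_i')\Big),$$
which is within $\epsilon/4$ of $\int_\Sigma f_i'\,\omega$.

Apply Lemma \ref{lem:rational} to $\hat\phi$, the functions $\hat f_i$, and $\epsilon/4$. It gives an arbitrarily small $\tau$ and an orbit set $\hat\cO$ of $\hat\phi^{\hat f}$, where $\hat f=f\circ b$ and $f=\sum_i\tau_if_i'$. The flows of $\hat f$ and $f$ are stationary near $b^{-1}(P)$ and $P$ respectively, and $b$ conjugates them elsewhere. Hence $b\circ\hat\phi^{\hat f}=\phi^f\circ b$. So the push-forward $\cO=b_*\hat\cO$, taken as a measure, is an orbit set of $\phi^f$. It satisfies $|\cO|=|\hat\cO|$ and $\cO(f_i')=\hat\cO(\hat f_i)$. Thus
$$\Big|\frac{\cO(f_i')}{|\cO|}-\int_\Sigma f_i'\,\omega\Big|<\frac\epsilon2 .$$
Replacing $f_i'$ by $f_i$ changes each of the two terms by less than $\epsilon/4$, which gives \eqref{eq:near}. \qed

\subsection{Proof of Proposition \ref{prop:liouville}}
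Fix $\phi\in\cG\cap\Phi$ and $r\geq1$. It suffices to find maps in $\cN$ arbitrarily $C^r$-close to $\phi$. We may assume that $\phi\notin\cN$. By Theorem \ref{thm:LS}, $g\geq1$ and $\phi$ has exactly $n_g$ periodic points, all hyperbolic. Below, $C$ denotes constants that depend only on $\phi$ and $r$.

Let $n$ be large, and take $q$ and $\Gamma$ as in \eqref{eq:liouville}. The class $\Gamma/q-\cC(\phi)$ has degree zero, so it equals $\iota_*\zeta$ for some $\zeta$ with $\|\zeta\|\leq Cq^{-n}$. Let $T_1$ be the endpoint of the isotopy that Lemma \ref{lem:twist} gives for $\zeta$ and the empty set. Choose an arbitrarily small Hamiltonian diffeomorphism $\psi$ such that $\phi_1=\phi\circ T_1\circ\psi$ is nondegenerate. By \eqref{eq:flux}, the class $q\,\cC(\phi_1)=\Gamma$ is integral.

For large $n$, the periodic orbits of $\phi$ continue to hyperbolic orbits of $\phi_1$, with $n_g$ points in total. The orbit set given by Theorem \ref{thm:generator} has $|\cO|>n_g$, and hyperbolic orbits occur in it with coefficient $1$. It must therefore involve a further simple orbit, whose period is at most $Cq$. Let $Q$ be the union of this orbit and the continued ones. Then $n_g<|Q|\leq Cq$, and for $n>r+1$,
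$$(|Q|+1)^{r+1}\|\zeta\|\leq Cq^{r+1-n}\leq C\,2^{r+1-n}.$$

For large $n$ we can thus apply Lemma \ref{lem:twist} to $-\zeta$ and $Q$. Call the resulting endpoint $T_2$, and put $\phi_2=\phi_1\circ T_2$. This map agrees with $\phi_1$ near $Q$, so $Q$ is a union of nondegenerate periodic orbits of $\phi_2$. The isotopy ending at $T_1\circ\psi\circ T_2$ has rotation vector zero, so $\phi_2\in\Phi$. Hence $\phi_2\in\cN$. Finally, $\phi_2$ is as $C^r$-close to $\phi$ as we wish when $n$ is large and $\psi$ is small. \qed

\section{Proofs of supporting lemmas}\label{sec:lemmaProofs}

\subsection{Proof of Lemma \ref{lem:rational}}
Rescaling the area form only rescales $\tau$, and adding constants to the $f_i$ changes nothing. So we assume that the area is $1$ and that $\bar f_i=0$. Write $f^\tau=\sum_i\tau_if_i$. Let $\delta>0$ be any number small enough that
\begin{equation}\label{eq:small}
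\|f_i\circ\varphi^t_{f^\tau}-f_i\|_{C^0}<\epsilon/2\qquad\text{for }|\tau|\leq\delta,\ t\in[0,1],\ 1\leq i\leq N.
\end{equation}
We will find the required $\tau$ in the ball $|\tau|\leq\delta$.

Write $\phi=\phi_0^K$, where $\phi_0$ is nondegenerate and $K\in\cH$ is supported in $t\in(1/2,1)$. Choose $\chi\geq0$ supported in $(0,1/2)$ with $\int\chi=1$. Define a family on the cube $[-2\delta,2\delta]^N$ by
$$H^\tau(t,x)=K(t,x)+\chi(t)f^\tau(x).$$
Then $\phi_0^{H^\tau}=\phi^{f^\tau}$. We apply Theorem \ref{thm:PFH} with base map $\phi_0$.

By (P1) and (P2), the functions $\tau\mapsto\ell_m(H^\tau)$ are uniformly Lipschitz and converge pointwise to the constant $c=\int\!\int K\omega\,dt$. Hence they converge uniformly. Fix $m$ such that $|\ell_m(H^\tau)-c|<\epsilon\delta/16$ on the cube.

Choose families $H_j\to H$ that are nondegenerate for almost every parameter. Let $e_j$ be the convolution of $\tau\mapsto\ell_m(H_j^\tau)$ with a smooth probability density supported in the ball of radius $\delta/j$. For large $j$, (P1) gives $|e_j-c|<\epsilon\delta/16$ on the ball $|\tau|\leq\delta$. The smooth function
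$$e_j(\tau)+\frac{\epsilon}{8\delta}|\tau|^2$$
is then smaller at the center of this ball than anywhere on its boundary. It has an interior minimum $\tau^j$, and there $|\nabla e_j(\tau^j)|\leq\epsilon/4$.

By Rademacher's theorem, $\nabla e_j(\tau^j)$ is an average of gradients of $\tau\mapsto\ell_m(H_j^\tau)$, taken at parameters within $\delta/j$ of $\tau^j$ to which (P3) applies. An average of vectors in $\bR^N$ lies in their convex hull. By (P3) and Carath\'eodory's theorem,
$$\nabla e_j(\tau^j)=\sum_{n=0}^Nw_{j,n}\,v_{p_{j,n}}(H_j,\tau^{j,n},x_{j,n}).$$
Here the weights $w_{j,n}\geq0$ sum to $1$, we have $|\tau^{j,n}-\tau^j|\leq\delta/j$ and $p_{j,n}\leq d_m$, and $x_{j,n}$ is fixed by the $p_{j,n}$-th iterate of $\phi_0^{H_j^{\tau^{j,n}}}$.

Pass to a subsequence along which $p_{j,n}=p_n$ is constant and $\tau^j\to\tau$, $w_{j,n}\to w_n$, $x_{j,n}\to x_n$. Then $|\tau|\leq\delta$, each $x_n$ is fixed by $(\phi^{f^\tau})^{p_n}$, and
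$$\Big|\sum_nw_n\,v_{p_n}(H,\tau,x_n)\Big|\leq\epsilon/4.$$
Let $S_n$ be the simple orbit of $x_n$. By \eqref{eq:small}, the $i$-th coordinate of $v_{p_n}(H,\tau,x_n)$ is within $\epsilon/2$ of $S_n(f_i)/|S_n|$. So the orbit set $\cO=\sum_{w_n>0}(w_n/|S_n|)\,S_n$ satisfies $|\cO|=1$ and $|\cO(f_i)|\leq3\epsilon/4$. \qed

\subsection{Proof of Lemma \ref{lem:blowup}}
The construction takes place near each orbit separately. Consider one orbit $S=\{x_1,\dots,x_p\}$, with $\phi(x_l)=x_{l+1}$ and prescribed area $a$.

\subsubsection{A generating Hamiltonian with even Taylor series}
The eigenvalues of $D\phi^p(x_1)$ are not roots of unity. By the formal Birkhoff normal form \cite[\S23]{SM71}, a formal area-preserving change of coordinates turns $\phi^p$ into a series that commutes with $z\mapsto-z$. This holds in both the elliptic and the hyperbolic case. Borel's lemma, applied to a generating function, realizes the change of coordinates smoothly. We obtain a Darboux chart centered at $x_1$ in which the germ $F$ of $\phi^p$ has only odd-degree terms in its Taylor series. Transport this chart to $x_2,\dots,x_p$ by $\phi$. In these charts, $\phi$ is the identity near $x_1,\dots,x_{p-1}$ and is $F$ near $x_p$.

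Join the identity to $DF(0)$ in $\mathrm{SL}_2(\bR)$, and then join $DF(0)$ to $F$ by the germs $z\mapsto F(tz)/t$. After reparameterization, this is a smooth path of area-preserving germs that fix $0$ and have odd Taylor series. Its generating vector fields also have odd Taylor series. So it is generated by a Hamiltonian $G_t$ with $G_t(0)=0$ whose Taylor series at $0$ is even.

\subsubsection{Inserting the disks}
Write $z=re^{2\pi i\theta}$ and $s=\pi r^2$, so that $\omega=ds\wedge d\theta$. The function $G_t(re^{2\pi i\theta})$ is smooth in $(t,r,\theta)$, and its odd-order $r$-derivatives vanish at $r=0$. The operator $\partial_s=(2\pi r)^{-1}\partial_r$ preserves the class of such functions. Hence $G_t$ is smooth in $(t,s,\theta)$ up to the circle $s=0$, on which it vanishes.

At each $x_l$, replace the punctured chart $\{0<s<s_0\}$ by the disk $\{-a\leq s<s_0\}$. This disk has area form $ds\wedge d\theta$ and smooth coordinate $\sqrt{(s+a)/\pi}\,e^{2\pi i\theta}$. The result is $(\hat\Sigma,\hat\omega)$. The map $b$ collapses each cap $\{s\leq0\}$, which has area $a$, to the corresponding point $x_l$.

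Extend $G_t$ smoothly over the cap, making it zero near the center. Its flow preserves the circle $s=0$, because $G_t$ vanishes there. So its time-one map $\hat F$ is defined near the cap, preserves the cap, and agrees with $F$ for small $s>0$. Define $\hat\phi$ to be $\phi$ outside the caps, the identity in coordinates from the $l$-th cap to the next for $l<p$, and $\hat F$ from the last cap to the first. This is a smooth area-preserving diffeomorphism with $b\circ\hat\phi=\phi\circ b$. Properties (i) and (ii) hold by construction.

\subsubsection{The asymptotic cycle}
The map $b$ collapses disjoint disks, so it is a homotopy equivalence. By the homology exact sequence of a mapping torus and the five lemma, the induced map $M_{\hat\phi}\to M_\phi$ is an isomorphism on homology.

Let $u\in H^1(M_\phi;\bR)$ and $c_j=\langle u,[S_j]\rangle/|S_j|$. A tubular neighborhood of $\Theta_{S_j}$ retracts onto it, so $u$ has a representative $\alpha$ that equals $c_j\,dt$ near $\Theta_{S_j}$ for each $j$. The pull-back of $u$ is represented by the smooth form that equals $\alpha$ outside the suspended caps and $c_j\,dt$ on them. The suspension of the caps over $S_j$ has volume $a_j|S_j|$. By \eqref{eq:cycle}, the pull-back of $u$ pairs with $\cC(\hat\phi)$ to give
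$$\langle u,\cC(\phi)\rangle+\sum_jc_ja_j|S_j|=\Big\langle u,\ \cC(\phi)+\sum_ja_j[S_j]\Big\rangle.$$
This proves (iii). \qed

\subsection{Proof of Lemma \ref{lem:boxes}}
For an elliptic point the statement is (G3). Let $z$ be hyperbolic, and pass to an iterate that fixes $z$ and its four branches. Take coordinates near $z$ in which the local unstable and stable manifolds are the horizontal and vertical axes.

By Theorem \ref{thm:LS}(i), some unstable branch $\Lambda^u$ crosses some stable branch $\Lambda^s$ transversally. By the inclination lemma, $\Lambda^u$ contains disjoint arcs that converge in $C^1$ to a segment of the horizontal axis, from the side of $\Lambda^s$. Likewise, $\Lambda^s$ contains disjoint arcs that converge to a segment of the vertical axis, from the side of $\Lambda^u$. Take three of the former arcs and two of the latter. The two outer horizontal arcs and the two vertical arcs bound a closed disk $Q$ with $z\notin Q$. The middle horizontal arc passes through its interior.

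By Theorem \ref{thm:LS}(iii), each of the four branches meets the interior of $Q$. Each also has points near $z$, so it meets $\partial Q$. The second unstable branch is disjoint from $\Lambda^u$, so it meets $\Lambda^s$. In the same way, the second stable branch meets $\Lambda^u$. Thus every branch contains a homoclinic point, which is transverse by (G2).

The inclination lemma now gives arcs of $W^u(z)$ that approach the horizontal axis from both sides, and arcs of $W^s(z)$ that approach the vertical axis from both sides. One arc of each of these four kinds cuts out an arbitrarily small box with $z$ in its interior. \qed

\subsection{Proof of Lemma \ref{lem:planar}}
For a point of $U$, take a small disk. For the other points, consider the compact invariant set $E=\Sigma\setminus U$.

Call an open set \emph{planar} if any two loops in it have algebraic intersection number zero. Call a component of $E$ \emph{bad} if it has no planar open neighborhood. Any $j$ distinct bad components have pairwise disjoint neighborhoods, and each of these contains two loops with nonzero intersection number. These loops span a symplectic subspace of $H_1(\Sigma;\bR)$ of dimension $2j$. So there are at most $g$ bad components.

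The map $\phi$ permutes the bad components, so each is invariant under an iterate of $\phi$. That iterate preserves area and hence has no wandering points. A bad component contains no periodic points and is not all of $\Sigma$. By Theorem \ref{thm:Kor} it has an annular neighborhood, which is planar. Hence there are no bad components.

Now let $x\in E$, let $K$ be its component, and let $O$ be a planar open neighborhood of $K$. Removing a point of $U$ from $O$ if necessary, we assume that $O\neq\Sigma$. Since $E$ is compact, there is a set $K'$, open and closed in $E$, with $K\subset K'\subset O$. Choose a smooth function $\kappa:\Sigma\to[0,1]$ that equals $1$ near $K'$ and $0$ near $(E\setminus K')\cup(\Sigma\setminus O)$. Let $c\in(0,1)$ be a regular value, and let $Z$ be the component of $\{\kappa\geq c\}$ that contains $x$. Then $Z\subset O$, so $Z$ has genus zero and nonempty boundary. Its boundary lies in $\{\kappa=c\}\subset U$. \qed

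\subsection{Proof of Lemma \ref{lem:twist}}
Fix embedded annuli $A_1,\dots,A_{2g}$ whose core classes $[A_j]$ form a basis of $H_1(\Sigma;\bR)$. Give them coordinates $(y,\theta)\in[0,c]\times\bR/\bZ$ with $\omega=dy\wedge d\theta$. For a smooth function $h$ compactly supported in $(0,c)$, the isotopy
$$(y,\theta)\mapsto(y,\theta+th(y))$$
of $A_j$ extends by the identity to $\Sigma$. It preserves area and has rotation vector $(\int h)\,[A_j]$.

Write $\zeta=\sum_j\zeta_j[A_j]$. For each $j$ there is an open interval $J_j\subset(0,c)$ of length $c/(|Q|+1)$ such that $J_j\times\bR/\bZ$ misses $Q$. Rescaling a fixed bump function gives $h_j$, compactly supported in $J_j$, with
$$\int h_j=\zeta_j,\qquad\|h_j\|_{C^r}\leq C\,(|Q|+1)^{r+1}\|\zeta\|,$$
where $C$ is independent of $Q$ and $\zeta$. The composition of the $2g$ resulting isotopies has rotation vector $\zeta$ and is the identity near $Q$. Its endpoint is $\epsilon$-close to the identity in $C^r$ when $\eta$ is small enough. \qed

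\end{document}
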